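\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\GG{\mathbf{G}}
\def\TT{\mathbf{T}}
\def\bS{\mathbf{S}}
\def\EE{\mathbf{E}}
\def\SL{\mathbf{SL}}
\def\sK{\mathcal{K}}
\def\sV{\mathcal{V}}
\def\sL{\mathcal{L}}
\def\sB{\mathcal{B}}
\def\hh{\mathfrak{h}}
\def\kbar{\bar{k}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Witt}{Witt}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\dv}{div}

\title[Galois cohomology of $\EE_8$]
{Galois cohomology of groups of type $\EE_8$ at the prime 2}
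\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\GG$ be a group of type $\EE_8$ over a perfect field $k$.
Using quadratic forms on curves of genus 4, we eliminate the prime 2 from
Serre's Conjecture~II for $\GG$ and from Tits' question on solvable splitting fields.
In particular, if $\cd_3(k)\le1$ and $\cd_5(k)\le1$, then every $\GG$-torsor is split
by a solvable extension, and if moreover $\cd(k)\le2$, then $H^1(k,\GG)=1$.
As an example, we describe $H^1(k,\GG)$ by Kac labelings for a class of formally real fields.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $\GG$ be a simply connected semisimple group over a perfect field $k$.
When $k=\R$, the set $H^1(k,\GG)$ is known explicitly: for inner forms of compact groups,
Borovoi and Timashev \cite{BT} read it off from Kac labelings of the extended Dynkin diagram,
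starting from the fact that all cohomology classes come from one maximal torus.
Over a general field the torus depends on the class, and the Galois group may act on it
through the whole Weyl group.
This difficulty is most serious in type $\EE_8$, where two old problems are open.

The first is Serre's Conjecture~II \cite[Section III.3.1]{S1}: if $\cd(k)\le2$, then $H^1(k,\GG)=1$.
For classical groups it was proved by Merkurjev and Suslin and by Bayer-Fluckiger and Parimala \cite{BP1}.
For $\EE_8$ it is known over fields of special origin, such as non-archimedean local fields,
totally imaginary number fields (see \cite[Chapter 6]{PR}),
fraction fields of certain two-dimensional henselian rings \cite{CTGP},
and function fields of complex surfaces \cite{dJHS}.
Two results apply to abstract fields.
The set $H^1(k,\EE_8)$ is trivial if $\cd_p(k)\le1$ for each of the torsion primes $p=2,3,5$,
see \cite[Section 4]{S2}.
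And by a theorem of Gille \cite[Th\'eor\`eme 11]{G1}, based on an argument of Chernousov,
the conjecture holds for torsors split by a tower of cyclic extensions of degrees 2, 3 and 5.
See \cite{G2} for a detailed account.

The second problem is a question of Tits: is every torsor of type $\EE_8$ split by a solvable extension?
For the other simple types this follows from \cite[Th\'eor\`eme 2]{Ti}.
The question is discussed by Chernousov, Gille and Reichstein \cite[Problem 1.2]{CGR}
and by Reichstein \cite{Re}, who bounds the resolvent degree of $\EE_8$ by 5.

Here we settle the 2-primary part of both problems.

\begin{theorem*}
Let $\GG$ be a group of type $\EE_8$ over a perfect field $k$ with $\cd_3(k)\le1$ and $\cd_5(k)\le1$.
\begin{enumerate}
\item[(i)] Every $\GG$-torsor is split by a Galois extension of degree $2^a3^b$.
No condition on $\cd_2(k)$ is needed.
\item[(ii)] If $\cd(k)\le2$, then $H^1(k,\GG)=1$.
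\end{enumerate}
\end{theorem*}

We deduce this from Theorem \ref{t:main}, which has no hypothesis on $\cd_3$ and $\cd_5$.
Over any perfect field, each class of 2-power order in $H^1(k,\TT)$,
where $\TT$ is a maximal torus of the split group of type $\EE_8$,
is killed by a Galois extension of degree $2^a3^b$.
Consequently, both problems reduce to classes of order $3^a5^b$.
We do not treat those classes, so Conjecture~II and Tits' question for $\EE_8$ remain open in general.

The proof uses a feature of the prime 2.
If $\Lambda$ is the root lattice with an arbitrary Galois action through the Weyl group,
then in characteristic 0 the module $\Lambda/2\Lambda$ is the 2-torsion of the Jacobian
of a trigonal curve of genus 4.
This goes back to the classical theory of del Pezzo surfaces of degree 1;
we use it in the form given by Thorne \cite{Th} and Laga \cite{La}.
Although the roots themselves may form a single Galois orbit of length 240,
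the cohomology of this curve can be controlled by solving equations of degree at most 4.

The paper is organized as follows.
Section \ref{s:notation} fixes notation.
The key step is in Section \ref{s:forms}: over a field without quadratic and cubic extensions,
an anisotropic unramified quadratic form on such a curve has dimension at most 6.
In Section \ref{s:vanishing} we deduce that $H^i(k,\Lambda/2\Lambda)=0$ for all $i\ge2$ over these fields.
In Section \ref{s:torsors} we prove Theorem \ref{t:main} and the theorem above.
As an example, in Section \ref{s:real} we extend the description of $H^1(\R,\EE_8)$ by Kac 2-labelings
to a class of formally real fields of virtual cohomological dimension at most 2.

\section{Notation}\label{s:notation}

The base field $k$ is always perfect, with algebraic closure $\kbar$ and absolute Galois group $\Gamma_k$.
For a field or a scheme $X$ we abbreviate $H^i_{\text{\rm\'et}}(X,\Z/2\Z)$ to $H^i(X)$.

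Let $\Lambda$ be the root lattice of type $\EE_8$; we identify roots with coroots.
Its isometry group is the Weyl group $W$, of order $2^{14}\cdot3^5\cdot5^2\cdot7$.
For a continuous homomorphism $\rho\colon\Gamma_k\to W$, let $M_\rho$ be the group $\Lambda/2\Lambda$
with $\Gamma_k$ acting through $\rho$.
If $\TT$ is a maximal torus in a $k$-group of type $\EE_8$, then its cocharacter group is $\Lambda$,
with $\Gamma_k$ acting through some $\rho$.
When $\chr k\ne2$, we have $\TT[2]\simeq M_\rho$.

\begin{definition}
The field $k$ is {\em $\{2,3\}$-closed} if it has no extension of degree 2 or 3.
\end{definition}

Over a $\{2,3\}$-closed field, {\em every polynomial of degree at most $4$ splits into linear factors},
because a nontrivial subgroup of $S_4$ has a quotient of order 2 or 3.

For any $k$, let $k_{2,3}$ be the compositum of all Galois extensions of $k$ whose degree has the form $2^a3^b$.
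Its Galois group over $k$ is the maximal pro-$\{2,3\}$ quotient of $\Gamma_k$.
The class of $\{2,3\}$-groups is closed under extensions, so $\Gamma_{k_{2,3}}$ has no nontrivial quotient in this class.
Hence $k_{2,3}$ is $\{2,3\}$-closed.

Quadratic forms will be considered only over fields $F$ of characteristic 0 in which $-1$ is a square.
We write $\Witt(F)$ for the Witt ring and $I^j(F)$ for the $j$-th power of its fundamental ideal.
The group $I^j(F)$ is generated by the Pfister forms
$\langle\!\langle f_1,\dots,f_j\rangle\!\rangle=\langle1,f_1\rangle\otimes\dots\otimes\langle1,f_j\rangle$.
For each closed point $x$ of a smooth curve with function field $F$ we fix a uniformizer $\pi_x$.
The second residue map $\partial_x\colon\Witt(F)\to\Witt(k(x))$ is defined by
\[
\partial_x\langle u\rangle=0,\qquad \partial_x\langle u\pi_x\rangle=\langle u(x)\rangle
\qquad\text{for units $u$ at $x$}.
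\]
It takes $I^{j+1}(F)$ into $I^j(k(x))$.
A form is {\em unramified} if all its residues vanish.
We need the following three results.
\begin{enumerate}
\item[(Q1)] There are isomorphisms $e_j\colon I^j(F)/I^{j+1}(F)\to H^j(F)$
taking Pfister forms to symbols \cite{Vo,OVV}. They commute with the residue maps.
\item[(Q2)] A nonzero anisotropic form in $I^j(F)$ has dimension at least $2^j$ \cite{AP}.
\item[(Q3)] A class in $\Witt(k(z))$ that is unramified on the affine line
comes from $\Witt(k)$ \cite[Theorem 5.3]{Mi}.
\end{enumerate}

\section{Quadratic forms on curves of genus 4}\label{s:forms}

In this section $k$ is a $\{2,3\}$-closed field of characteristic 0.
Every element of $k$ is a square, so $I(k)=0$.
A closed point of a $k$-variety has degree 1 or degree at least 5.

Let $C$ be the smooth projective model of a smooth affine curve
\begin{equation}\label{e:curve}
y^3=z^5+A(z)\,y+B(z),\qquad A,B\in k[z],\quad \deg A\le3,\quad \deg B\le3,
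\end{equation}
and let $F=k(C)$.
The curve has a single point $\infty$ at infinity.
This point is rational, and $z$ and $y$ have poles there of orders 3 and 5.
The monomials $z^ry^s$ with $s\le2$ form a basis of the affine coordinate ring
and have pairwise distinct pole orders $3r+5s$.
The missing orders are $1,2,4,7$, so $C$ has genus 4.
Writing $\sL(m)=H^0(C,\mathcal{O}(m\infty))$, we obtain
\begin{equation}\label{e:spaces}
\sL(2)=k,\qquad \sL(8)=\operatorname{span}_k(1,z,z^2,y,zy),\qquad \dim\sL(m)=m-3\quad(m\ge7).
\end{equation}

Our first proposition adapts to $C$ the degree reduction used by Milnor \cite{Mi}
and by Bass and Tate \cite{BaT} on the line.

\begin{proposition}\label{p:onto}
For every $j\ge1$ the map
\[
\partial=(\partial_x)\colon\ I^{j+1}(F)\longrightarrow\bigoplus_{x\in C}I^j(k(x)),
\]
where $x$ runs over the closed points, is surjective.
\end{proposition}

\begin{proof}
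We show by induction on $n=\deg x$ that the summand $I^j(k(x))$ lies in the image.
For $n=1$ this summand is zero, so let $n\ge5$.
Call $h\in F^\times$ {\em small} if its divisor is supported on points of degree less than $n$.
A small function is a unit at $x$.

We claim that every $f\in k(x)^\times$ equals $h(x)$ modulo squares, for some small $h$.
It suffices to find a $k$-subspace $E\subset F$ with $2\dim E>n$ whose nonzero elements are all small.
Indeed, the $k$-linear map
\[
E\oplus E\to k(x),\qquad (h',h'')\mapsto h'(x)-f\,h''(x)
\]
then has a nonzero element $(h',h'')$ in its kernel.
Evaluation at $x$ is injective on $E$, so both $h'$ and $h''$ are nonzero, and we take $h=h'h''$.

If $n\ge9$, let $E=\sL(n-1)$.
Its nonzero elements have zero divisors of degree at most $n-1$, and $2\dim E=2(n-4)>n$.
If $5\le n\le8$, let $E$ be the space of polynomials in $z$ of degree at most 4, so that $2\dim E=10>n$.
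A nonzero element of $E$ is a constant times a product of factors $z-c$ with $c\in k$.
The zero divisor of $z-c$ has degree 3, so this element is small.
The claim is proved.

Since $\dim\sL(n+4)=n+1$, there is a nonzero $g\in\sL(n+4)$ vanishing at $x$. Then
\[
\dv(g)=x+R-(n+4)\infty,
\]
where $R$ is effective of degree 4.
In particular, $R$ is supported on rational points and $u=g/\pi_x$ is a unit at $x$.

Given $f_1,\dots,f_j\in k(x)^\times$, choose small $h_1,\dots,h_j$ as in the claim, and set
$\varphi=\langle\!\langle g,h_1,\dots,h_j\rangle\!\rangle$. We have
\begin{equation}\label{e:res}
\partial_x\varphi=\langle u(x)\rangle\otimes\langle\!\langle f_1,\dots,f_j\rangle\!\rangle.
\end{equation}
At every other point of degree at least $n$, the functions $g,h_1,\dots,h_j$ are units,
so $\varphi$ has zero residue.
By the induction hypothesis the residues at points of smaller degree can be cancelled.
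Thus the element \eqref{e:res} of the summand $I^j(k(x))$ lies in the image of $\partial$.
As the $f_i$ vary, these elements generate $\langle u(x)\rangle I^j(k(x))=I^j(k(x))$.
\end{proof}

\begin{lemma}\label{l:two}
Any two quadratic forms on a $k$-vector space of dimension at least $3$ have a common nontrivial zero.
\end{lemma}

\begin{proof}
We may assume that the dimension is 3.
Since $k$ is quadratically closed, the zero locus of the first form in $\mathbb{P}^2$
contains a line defined over $k$ or is a smooth conic with a rational point.
Parametrize this line or conic by $\mathbb{P}^1$.
The second form pulls back to a binary form of degree 2 or 4, which has a rational zero.
\end{proof}

\begin{theorem}\label{t:six}
An anisotropic unramified quadratic form over $F$ has dimension at most $6$.
\end{theorem}

\begin{proof}
If such a form represents 1, write it as $\langle1\rangle\perp q$.
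Then $q$ is anisotropic and unramified, and it does not represent 1, because $\langle1,1\rangle$ is isotropic.
So it suffices to derive a contradiction from the following assumption:
\[
\text{$q$ is anisotropic and unramified, $N=\dim q\ge6$, and $q$ does not represent 1.}
\]
Let $V$ be the underlying $F$-space, and let $\beta$ be the symmetric bilinear form with $\beta(v,v)=q(v)$.

\smallskip
{\em Step 1. A space of sections.}
A form over the fraction field of a Dedekind domain whose second residues all vanish
has a self-dual lattice \cite[Chapter IV, Theorem 3.1]{MH}.
Apply this to the coordinate ring of $C\smallsetminus\{\infty\}$ and to the local ring at $\infty$.
We obtain a vector bundle $\sV$ on $C$ with generic fibre $V$, on which $\beta$ is a perfect pairing.
In particular $\deg\sV=0$.
Set $H=H^0(C,\sV(4\infty))\subset V$. By Riemann--Roch,
\[
\dim_k H\ge 4N+N(1-4)=N\ge6.
\]
For $v,w\in H$ we have $\beta(v,w)\in\sL(8)$.
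By \eqref{e:spaces} there is a unique expression
\[
\beta(v,w)=\beta_0(v,w)+\beta_1(v,w)\,y+\beta_2(v,w)\,zy,
\]
where $\beta_0(v,w)\in k[z]$ has degree at most 2
and $\beta_1,\beta_2$ are $k$-valued symmetric bilinear forms on $H$.

\smallskip
{\em Step 2. A plane on which $\beta_1$ and $\beta_2$ vanish.}
By Lemma \ref{l:two} there is a nonzero $v_1\in H$ with $\beta_1(v_1,v_1)=\beta_2(v_1,v_1)=0$.
The subspace
\[
\{w\in H\mid \beta_1(v_1,w)=\beta_2(v_1,w)=0\}
\]
has dimension at least 4 and contains $v_1$.
Applying Lemma \ref{l:two} to a complement of $kv_1$ in this subspace,
we find $v_2\notin kv_1$ such that $\beta_1$ and $\beta_2$ vanish identically on $kv_1+kv_2$.
Thus all the entries $\beta(v_r,v_s)$ are polynomials in $z$ of degree at most 2.

\smallskip
{\em Step 3. The vectors $v_1,v_2$ are linearly independent over $k(z)$.}
Suppose that $p_1v_1+p_2v_2=0$, where $p_1,p_2\in k[z]$ are not both zero.
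Let $d$ be the larger of their degrees, let $c_r$ be the coefficient of $z^d$ in $p_r$,
and set $v=c_1v_1+c_2v_2\ne0$. Then
\[
z^dv=-(p_1-c_1z^d)\,v_1-(p_2-c_2z^d)\,v_2
\]
has a pole of order at most $3(d-1)+4$ at $\infty$.
Hence $v\in H^0(C,\sV(\infty))$, and $q(v)\in\sL(2)=k$.
As $q$ is anisotropic, $q(v)$ is a nonzero constant, and therefore a square.
So $q$ represents 1, contrary to our assumption.

\smallskip
{\em Step 4. Conclusion.}
By Steps 2 and 3, the restriction of $q$ to $k(z)v_1\oplus k(z)v_2$
is an anisotropic binary form $q_0$ over $k(z)$.
Its determinant $\delta=\det(\beta(v_r,v_s))$ is a nonzero polynomial of degree at most 4,
so all the roots of $\delta$ lie in $k$.
Consider
\[
\psi=\langle1\rangle\perp q_0\perp\langle\delta\rangle\ \in\ I^2(k(z)).
\]
At a closed point of the affine line where $\delta$ does not vanish,
$\psi$ has a unimodular Gram matrix, and its residue is zero.
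At a root of $\delta$ its residue lies in $I(k)=0$.
By (Q3), $\psi$ comes from $\Witt(k)=\Z/2\Z$. Having even dimension, it is hyperbolic.
Its three-dimensional subform $\langle1\rangle\perp q_0$ is therefore isotropic.
Since $q_0$ is anisotropic, it represents $-1$, and hence also 1.
Then $q$ represents 1, a contradiction.
\end{proof}

\section{Cohomology of $\Lambda/2\Lambda$}\label{s:vanishing}

\begin{proposition}\label{p:jac}
Let $k$ and $C$ be as in Section \ref{s:forms}, and let $J$ be the Jacobian of $C$.
Then $H^i(C)=0$ for $i\ge3$, and $H^i(k,J[2])=0$ for $i\ge2$.
\end{proposition}

\begin{proof}
Let $i\ge3$. Localization and purity give an exact sequence
\[
H^{i-1}(F)\to\bigoplus_x H^{i-2}(k(x))\to H^i(C)\to H^i(F)\to\bigoplus_x H^{i-1}(k(x)).
\]
The first arrow is surjective by (Q1) and Proposition \ref{p:onto} with $j=i-2$.
We show that the last arrow is injective.
Let $\gamma$ lie in its kernel, and write $\gamma=e_i(q)$ with $q\in I^i(F)$.
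For all $x$ we have $e_{i-1}(\partial_xq)=0$, that is, $\partial_xq\in I^i(k(x))$.
By Proposition \ref{p:onto} with $j=i$, there is $q'\in I^{i+1}(F)$ with the same residues as $q$.
The class $q-q'\in I^i(F)$ is unramified,
so by Theorem \ref{t:six} its anisotropic representative has dimension at most $6<2^i$.
By (Q2) we get $q=q'$ in $\Witt(F)$, and so $\gamma=0$.
This proves that $H^i(C)=0$.

Now consider the Hochschild--Serre spectral sequence
\[
E_2^{r,s}=H^r(k,H^s(C_{\kbar}))\ \Longrightarrow\ H^{r+s}(C).
\]
The coefficient modules for $s=0,1,2$ are $\Z/2\Z$, $J[2]$ and $\Z/2\Z$.
Since $I(k)=0$, (Q1) gives $E_2^{r,0}=E_2^{r,2}=0$ for $r\ge1$.
The generator of $E_2^{0,2}$ comes from the class of $\infty$ in $H^2(C)$, so all differentials vanish on it.
Hence the spectral sequence degenerates.
For $i\ge2$ the group $H^i(k,J[2])=E_2^{i,1}$ is thus a subquotient of $H^{i+1}(C)=0$.
\end{proof}

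We recall how the curves \eqref{e:curve} are related to $\EE_8$;
see \cite{Th} and \cite[Table 1 and Proposition 3.22]{La}.
Let $\hh=\Lambda\otimes\Q$, viewed as an affine space, and let $\hh^{\rm rs}$ be the complement of the root hyperplanes.
The quotient $\hh/W$ has coordinates $p_2,p_8,p_{12},p_{14},p_{18},p_{20},p_{24},p_{30}$ such that the curves
\[
y^3=z^5+(p_2z^3+p_8z^2+p_{14}z+p_{20})\,y+(p_{12}z^3+p_{18}z^2+p_{24}z+p_{30})
\]
are smooth over $\hh^{\rm rs}/W$.
The 2-torsion of the relative Jacobian of their projective models is the local system
associated with the $W$-covering $\hh^{\rm rs}\to\hh^{\rm rs}/W$ and the $W$-module $\Lambda/2\Lambda$.

\begin{theorem}\label{t:vanishing}
Let $k$ be a perfect $\{2,3\}$-closed field.
Then for every continuous homomorphism $\rho\colon\Gamma_k\to W$ we have
\[
H^i(k,M_\rho)=0\qquad\text{for all }i\ge2.
\]
\end{theorem}

\begin{proof}
First assume that $\chr k=0$.
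The formula $\sigma*v=\rho(\sigma)\sigma(v)$ defines a semilinear action of $\Gamma_k$ on $\Lambda\otimes\kbar$.
By Hilbert's Theorem 90 its fixed vectors form a $k$-structure, so they are Zariski dense.
Choose a fixed vector $v\in\hh^{\rm rs}(\kbar)$.
Since $\sigma(v)=\rho(\sigma)^{-1}v$, the image of $v$ in $\hh^{\rm rs}/W$ is a $k$-point,
and the fibre over this point is the $W$-torsor defined by $\rho$.
The corresponding curve has the form \eqref{e:curve}, and its Jacobian satisfies $J[2]\simeq M_\rho$.
Proposition \ref{p:jac} applies.

Now assume that $\chr k=p>0$.
Both the hypothesis and the conclusion depend only on the profinite group $\Gamma_k$.
So it suffices to realize $\Gamma_k$ as an absolute Galois group in characteristic 0, which is standard.
Let $K$ be obtained from the fraction field of the ring of Witt vectors of $k$
by adjoining a compatible system of $n$-th roots of $p$ for all $n$ prime to $p$.
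The map $\Gamma_K\to\Gamma_k$ is surjective, and its kernel is the wild inertia group, a pro-$p$ group.
Since $\cd_p(k)\le1$, this surjection has a continuous homomorphic section
\cite[Sections I.3.4 and II.2.2]{S1}.
The fixed field of the image of this section is as required.
\end{proof}

\section{Torsors of type $\EE_8$}\label{s:torsors}

\begin{proposition}\label{p:torus}
Let $\TT$ be a maximal torus in a group of type $\EE_8$ over a perfect field $k$.
The group $H^1(k,\TT)$ is killed by $|W|$.
Its $p$-primary component vanishes in each of the following cases:
\begin{enumerate}
\item[(a)] $p\ge7$;
\item[(b)] $\cd_p(k)\le1$;
\item[(c)] $p=2$ and $k$ is $\{2,3\}$-closed.
\end{enumerate}
\end{proposition}

\begin{proof}
The torus is split by a Galois extension with group $\rho(\Gamma_k)\subset W$.
This gives the first assertion, and also (a) for $p>7$.

Let $p=7$. After an extension of degree prime to 7 we may assume that $\rho(\Gamma_k)$ is a 7-group.
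After conjugation it lies in the subgroup $S_8\subset W$ that permutes the coordinates
in the standard model of $\Lambda$.
In this model $\Lambda\otimes\Z[\frac12]=\Z[\frac12]^8$.
So $\TT$ is related to a quasi-trivial torus by an isogeny of 2-power degree,
and $H^1(k,\TT)$ has no 7-torsion.

If $p=\chr k$, then $\TT(\kbar)$ is uniquely $p$-divisible, and (b) and (c) are clear.
Otherwise the Kummer sequence gives an injection
\[
H^1(k,\TT)/p\hookrightarrow H^2(k,\TT[p]).
\]
The target vanishes by hypothesis in case (b), and by Theorem \ref{t:vanishing} in case (c).
The $p$-primary component of $H^1(k,\TT)$ is then $p$-divisible and of finite exponent, hence zero.
\end{proof}

We use two known results on the split group $\GG$ of type $\EE_8$ over a perfect field $k$.
\begin{enumerate}
\item[(St)] Every class in $H^1(k,\GG)$ comes from $H^1(k,\TT)$ for some maximal torus $\TT\subset\GG$
(Steinberg \cite[Theorem 11.1]{St}).
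\item[(Gi)] If $\cd(k)\le2$, then a class in $H^1(k,\GG)$ that is split by a cyclic extension
of degree 2, 3 or 5 is trivial (Gille \cite[Th\'eor\`eme 11]{G1}).
\end{enumerate}
For $t\in H^1(k,\TT)$ we denote by $[t]$ its image in $H^1(k,\GG)$.
We can now state the main result.

\begin{theorem}\label{t:main}
Let $\GG$ be the split group of type $\EE_8$ over a perfect field $k$,
and let $\TT\subset\GG$ be any maximal torus.
Let $t\in H^1(k,\TT)$, and let $t'$ be the sum of its $3$-primary and $5$-primary components.
\begin{enumerate}
\item[(i)] The classes $t$ and $t'$ become equal over a Galois extension of $k$ of degree $2^a3^b$.
\item[(ii)] If $\cd(k)\le2$, then $[t]=1$ if and only if $[t']=1$.
In particular, $[t]=1$ whenever the order of $t$ is prime to $15$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{p:torus}(a), the order of $t-t'$ is a power of 2.
By Proposition \ref{p:torus}(c), this class vanishes over $k_{2,3}$.
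Hence it vanishes over a finite Galois subextension of $k_{2,3}/k$, which proves (i).

Assume that $\cd(k)\le2$ and that one of the classes $[t]$, $[t']$ is trivial.
By (i), the other one is split by a Galois extension $L/k$ of degree $2^a3^b$.
By Burnside's theorem $\operatorname{Gal}(L/k)$ is solvable, so there is a tower
$k=L_0\subset L_1\subset\dots\subset L_m=L$ of cyclic extensions of degrees 2 and 3.
Each $L_r$ is perfect and has cohomological dimension at most 2.
Applying (Gi) successively over $L_{m-1},\dots,L_0$, we see that the other class is trivial as well.
\end{proof}

The following corollary is the theorem stated in the introduction.

\begin{corollary}\label{c:serre}
Let $\GG$ be any group of type $\EE_8$ over a perfect field $k$ with $\cd_3(k)\le1$ and $\cd_5(k)\le1$.
Then every $\GG$-torsor is split by a solvable Galois extension of degree $2^a3^b$.
If in addition $\cd(k)\le2$, then $H^1(k,\GG)=1$.
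\end{corollary}

\begin{proof}
Suppose first that $\GG$ is split.
By (St) every class has the form $[t]$, and $t'=0$ by Proposition \ref{p:torus}(b).
Both assertions now follow from Theorem \ref{t:main}.

The split group of type $\EE_8$ is its own automorphism group.
So an arbitrary $\GG$ is a twist of it by a cocycle, and $H^1(k,\GG)$ is identified
with the cohomology set of the split group, compatibly with field extensions.
By the split case, any two elements of this set become equal over a Galois extension of degree $2^a3^b$,
and they are already equal if $\cd(k)\le2$.
\end{proof}

Note that the hypothesis on $\cd_3$ holds automatically in characteristic 3,
and the hypothesis on $\cd_5$ holds automatically in characteristic 5.

\section{Example: formally real fields}\label{s:real}

Let $\GG$ be the $\Q$-form of the compact group of type $\EE_8$ defined by a Chevalley basis,
with its standard maximal torus $\TT$.
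Then $\TT=\Lambda\otimes\bS$, where $\bS$ is the norm one torus of $\Q(\sqrt{-1})/\Q$.
Each root $\alpha$ determines a subgroup $\GG_\alpha\simeq\SL_1((-1,-1))$, normalized by $\TT$,
with maximal torus $\alpha\otimes\bS$.

By Kac's theorem, in the form \cite[Theorems 3.4 and 4.1]{BT}, there are bijections
\[
\sK_2\ \simeq\ (\Lambda/2\Lambda)/W\ \simeq\ H^1(\R,\GG),
\]
where $\sK_2$ is the set of Kac 2-labelings of the extended Dynkin diagram.
There are three labelings: the label 2 at the affine vertex,
or the label 1 at one of the two vertices with coefficient 2.
For $s$ in the three corresponding orbits, the numbers of roots $\alpha$ with $(\alpha,s)$ even
are 240, 128 and 112.

Let $k$ be a formally real field, and let $\Omega$ be its space of orderings, which is a profinite space.
For a finite set $X$, let $\mathcal{C}(\Omega,X)$ be the set of locally constant maps $\Omega\to X$.
Recall that $k$ has the {\em strong approximation property} (SAP)
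if every open and closed subset of $\Omega$ has the form $\{f<0\}$ for some $f\in k^\times$.

\begin{theorem}\label{t:real}
Let $k$ be a formally real field and let $L=k(\sqrt{-1})$.
Assume that $\cd(L)\le2$, $\cd_3(k)\le1$ and $\cd_5(k)\le1$.
\begin{enumerate}
\item[(i)] The map $H^1(k,\TT)\to H^1(k,\GG)$ is surjective.
\item[(ii)] If $k$ has SAP, then restriction to the real closures induces a bijection
\[
H^1(k,\GG)\ \xrightarrow{\ \sim\ }\ \mathcal{C}(\Omega,\sK_2).
\]
\end{enumerate}
\end{theorem}

The injectivity in (ii) is a case of the real Hasse principle conjectured by Colliot-Th\'el\`ene and Scheiderer.
That principle was proved by Scheiderer \cite{Sch} when $\cd(L)\le1$,
and by Bayer-Fluckiger and Parimala \cite{BP2} for classical groups.
The new input below is Corollary \ref{c:serre}.
The remaining steps follow the pattern familiar for number fields, see \cite[Chapter 6]{PR}.

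\begin{proof}
(i) Let $\sB$ be the variety of Borel subgroups of $\GG$.
Let $U\subset R_{L/k}(\sB_L)$ be the open subvariety of Borel subgroups that are opposite to their conjugates.
Over $\kbar$ this is the variety of pairs of opposite Borel subgroups, so it is homogeneous under $\GG$.
Conjugation acts on $\Lambda$ by $-1$, so a Borel subgroup containing $\TT_L$
is a $k$-point of $U$ with stabilizer $\TT$. Thus $U\simeq\GG/\TT$.

Let $c\in Z^1(k,\GG)$. By Corollary \ref{c:serre} its class is trivial over $L$.
Hence the twisted variety ${}_cU$ is isomorphic to a nonempty open subvariety
of the rational variety $R_{L/k}(\sB_L)$, and so it has a $k$-point.
By \cite[Section I.5.4, Proposition 37]{S1}, the class of $c$ comes from $\TT$.

(ii) We have $H^1(k,\TT)=\Lambda\otimes(k^\times/N_{L/k}L^\times)$.
Taking signs assigns to each $t$ in this group a map $s_t\in\mathcal{C}(\Omega,\Lambda/2\Lambda)$,
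and by SAP every such map occurs.
Let $\bar s_t\in\mathcal{C}(\Omega,\sK_2)$ be the map of $W$-orbits defined by $s_t$.

The twist of $\GG_\alpha$ by $t$ is $\SL_1(Q)$, where $Q$ is the quaternion algebra $(-1,-\alpha(t))$.
This algebra is split at $\omega\in\Omega$ exactly when $(\alpha,s_t(\omega))$ is odd.
So the signature at $\omega$ of the Killing form of ${}_t\GG$
determines the number of roots with $(\alpha,s_t(\omega))$ even, and hence determines $\bar s_t(\omega)$.
In view of (i), the rule $[t]\mapsto\bar s_t$ is a well-defined surjection $H^1(k,\GG)\to\mathcal{C}(\Omega,\sK_2)$,
and $\bar s_t(\omega)$ depends only on the restriction of $[t]$ to the real closure at $\omega$.

It remains to prove injectivity.
The embedding $\alpha\otimes\bS\subset\SL_1(Q)$ induces on $H^1$ the natural map
$k^\times/N_{L/k}L^\times\to k^\times/\Nrd Q^\times$.
Since $\cd(L)\le2$, an element of $k^\times$ that is positive at all orderings where $Q$ is nonsplit
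is a reduced norm \cite[Theorem 2.1]{BP2}.
By twisting, we conclude that
\begin{equation}\label{e:move}
[t+\alpha\otimes f]=[t]\qquad\text{whenever }\ \{f<0\}\subset\{(\alpha,s_t)\text{ is odd}\}.
\end{equation}
Given an open and closed subset $\Omega'\subset\Omega$, we can choose $f$ by SAP so that
\[
\{f<0\}=\Omega'\cap\{(\alpha,s_t)\text{ is odd}\}.
\]
Adding $\alpha\otimes f$ to $t$ then applies the reflection in $\alpha$ to $s_t$ on $\Omega'$,
and leaves $s_t$ unchanged elsewhere.
These operations generate the group $\mathcal{C}(\Omega,W)$.

Suppose that $\bar s_{t_1}=\bar s_{t_2}$.
Then $s_{t_1}$ and $s_{t_2}$ differ by an element of $\mathcal{C}(\Omega,W)$.
So we may assume that $s_{t_1}=s_{t_2}$, without changing $[t_1]$.
In terms of the simple roots we now have $t_2-t_1=\sum_{r=1}^8\alpha_r\otimes f_r$,
where each $f_r$ is totally positive.
Eight applications of \eqref{e:move} give $[t_1]=[t_2]$.
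\end{proof}

\end{document}
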